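# Critical amplitudes and a Yaglom theorem for percolation under the triangle condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Bernoulli bond percolation on a unimodular transitive graph satisfying the triangle condition. This condition is known to determine the critical exponents, through upper and lower bounds that differ by constant factors. We prove that the underlying limits exist. In particular, the percolation probability has a right derivative at $p_c$. We also construct the incipient infinite cluster, and establish a Kolmogorov estimate and a Yaglom theorem for the cluster explored by intrinsic distance.

## 1. Introduction: Models and results

### 1.1. Percolation under the triangle condition

Let $G=(V,E)$ be an infinite, connected, transitive graph of finite degree $\Delta$, with a root $o$. Under $\mathbb P_p$, the edges are open independently with probability $p$. Write $\omega\in\{0,1\}^E$ for the configuration and $K$ for the open cluster of $o$. Set
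$$\theta(p)=\mathbb P_p(|K|=\infty),\qquad \chi(p)=\mathbb E_p|K|,\qquad p_c=\inf\{p:\theta(p)>0\}.$$
Let $d_\omega$ be the graph distance in the open subgraph. We regard $K$ as a population whose $n$-th generation is $\partial B_n=\{x:d_\omega(o,x)=n\}$, and we put $Z_n=|\partial B_n|$ and $B_n=\bigcup_{m\le n}\partial B_m$. Finally, $T(x,y)=\mathbb P_{p_c}(x\leftrightarrow y)$, and $T^k$ is the $k$-th power of this matrix.

**Assumption 1.**

1. **Unimodularity:** every automorphism-invariant $\Phi:V^2\to[0,\infty]$ satisfies the mass-transport principle $\sum_y\Phi(o,y)=\sum_x\Phi(x,o)$. All Cayley graphs have this property.
2. **Triangle condition:** $T^3(o,o)<\infty$.

Aizenman and Newman [1] introduced the triangle condition. Their work and that of Barsky and Aizenman [2], extended to general transitive graphs in [21, 13], gives
$$\theta(p)\asymp p-p_c,\qquad \chi(p)\asymp (p_c-p)^{-1},\qquad \mathbb P_{p_c}(|K|\ge n)\asymp n^{-1/2}. \tag{1.1}$$
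The condition holds on $\mathbb Z^d$ for $d\ge 11$, and on sufficiently spread-out lattices for $d>6$ [7, 8]. Hutchcroft [12] verified it on nonamenable hyperbolic graphs. A recent preprint [19] proves $p_c<p_{2\to2}$ on every nonamenable transitive graph. This makes $T$ bounded on $\ell^2(V)$ and so implies the triangle condition.

We ask whether the ratios in (1.1) converge. Their limits are called *critical amplitudes*. On high-dimensional Euclidean lattices, the lace expansion gives exact asymptotics at and below $p_c$ and constructs the incipient infinite cluster; see for instance [9, 11]. Super-Brownian limits and exact one-arm asymptotics on these lattices were obtained recently by Blanc-Renaudie and Hutchcroft [3] and by Cabezas, Croydon, Fribergh and Kawamoto [4]. These results rely on the Euclidean setting. For general nonamenable graphs, the sharpest near-critical estimates we know are the two-sided bounds of [14].

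### 1.2. Main results

Assumption 1 is in force throughout. Our first theorem shows that the three amplitudes exist.

**Theorem 1.1.** *There are constants $A,\kappa,\sigma^2\in(0,\infty)$, depending only on $G$, for which the following hold.*

1. *As $p\downarrow p_c$, $\ \theta(p)\sim \dfrac{2\kappa}{\sigma^2}(p-p_c)$.*
2. *As $p\uparrow p_c$, $\ \chi(p)\sim \dfrac{A}{\kappa}(p_c-p)^{-1}$.*
3. *As $n\to\infty$, $\ \mathbb P_{p_c}(|K|\ge n)\sim\sqrt{\dfrac{2A}{\pi\sigma^2 n}}$.*

The product of the first two amplitudes is therefore $\pi$ times the square of the third, whatever the graph. On the $\Delta$-regular tree, $A=\Delta/(\Delta-1)$, $\kappa=\Delta-1$ and $\sigma^2=(\Delta-2)/\Delta$. The same constants appear in the Kolmogorov estimate.

**Theorem 1.2.** *For every $\gamma\in\mathbb R$ and $t>0$,*
$$\lim_{n\to\infty} n\,\mathbb P_{p_c+\gamma/n}(Z_{\lfloor tn\rfloor}>0)=\frac{2}{\sigma^2}\cdot\frac{\kappa\gamma}{1-e^{-\kappa\gamma t}},$$
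*where the last fraction means $1/t$ when $\gamma=0$.*

Next comes the Yaglom theorem. Let $\mathcal F_n$ be generated by the states of the edges touching $B_{n-1}$.

**Theorem 1.3.** *Let $p=p_c$.*

1. *We have $\mathbb E_{p_c}|B_n|\sim An$. The size-biased laws $|B_n|\cdot\mathbb P_{p_c}/\mathbb E_{p_c}|B_n|$ converge weakly to a law $\nu$ under which $K$ is infinite.*
2. *Let $W_n$ be the density of $\nu$ with respect to $\mathbb P_{p_c}$ on $\mathcal F_n$. Given $Z_n>0$, the variable $W_n/(\sigma^2n/2)$ converges in law to $\mathrm{Exp}(1)$.*
3. *Let $\bar Z_{n,\eta}$ be the average of $Z_m$ over $n\le m\le(1+\eta)n$. For every $x\ge0$,*
$$\lim_{\eta\downarrow0}\limsup_{n\to\infty}\left|\mathbb P_{p_c}\!\left(\frac{\bar Z_{n,\eta}}{A\sigma^2n/2}\le x\;\middle|\;Z_n>0\right)-(1-e^{-x})\right|=0.$$

The variable $W_n$ counts the $n$-th generation with each vertex weighted by its reproductive value; see (2.6). We do not prove the limit theorem for the unweighted single generation $Z_n$.

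By [19], the theorems apply to every nonamenable Cayley graph; that preprint is used for nothing else. On Euclidean lattices we claim no novelty at or below $p_c$. We know of no earlier proof of Theorem 1.1(1), even on $\mathbb Z^d$.

Our averaging step is in the spirit of Chen, Gu and Zhao [5], who treated critical branching random walk in a random environment, continuing work of Engländer and Peres [6]. They size-bias by the population martingale, as in [17]. They then show that the local branching variance averages to a constant along the spine, and that conditioning on survival does not disturb this averaging.

Here the environment is generated by the cluster itself, so neither the martingale nor the ergodic theorem is available in advance. We obtain both from a uniqueness theorem for measures on configurations with one infinite arm. Its proof moves a cut along the spine by mass transport. It is related to the pivotal-edge argument of Lyons and Schramm [18] and to the pairing of eigenmeasures by Sturm and Swart [22]. The Stein coupling that ends the proof in [5] needs independent subtrees, whereas we use an exponential martingale.

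Section 2 introduces the spinal decomposition and the change of measure, and states the uniqueness and averaging results. Section 3 proves Theorems 1.2 and 1.3, and Section 4 proves Theorem 1.1. The proofs postponed from Section 2 are in Section 5.

The letter $c$ denotes a finite constant that may change from line to line and never depends on $n$. We write $G_R(v)$ for the ball of radius $R$ in $G$, and $G_R=G_R(o)$. For a vertex set $S$, $\bar S$ is the set of edges touching $S$. For an edge set $F$, "off $F$" means without using edges of $F$. Paths are self-avoiding, clusters are subgraphs, and "invariant" refers to $\mathrm{Aut}(G)$.

## 2. Preliminaries

### 2.1. Preliminary results on intrinsic balls

Besides (1.1), we use the following consequences of Assumption 1.

**Theorem 2.1.**

1. (Kozma [15]) *$T^3(o,z)\to0$ as $z\to\infty$.*
2. (Kozma and Nachmias [16], Sapozhnikov [20]) *For all $r\ge1$, $\mathbb E_{p_c}|B_r|\le cr$. Moreover, percolation with parameter $p_c(G)$ on any subgraph $H\ni o$ satisfies $\mathbb P^H_{p_c}(Z_r>0)\le c/r$, with $c$ independent of $H$.*

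The published proofs of part 2 need only (1.1), so they apply to all graphs considered here.

Fix $\gamma\in\mathbb R$, set $p_n=p_c+\gamma/n$, and write $\mathbb P_n,\mathbb E_n$ for percolation at $p_n$. For each fixed $M\ge1$,
$$\mathbb E_n|B_r|\le cr,\qquad \mathbb P_n^H(Z_r>0)\le c/r\qquad(1\le r\le Mn). \tag{2.1}$$
For $\gamma>0$, keep each open edge with probability $p_c/p_n$. A given geodesic of length at most $Mn$ survives with probability bounded below, and it remains a geodesic. For $\gamma<0$, view $\mathbb P_n$ as percolation with parameter $p_c$ on a random subgraph.

Conditioning on $\mathcal F_m$ gives, for every $p$,
$$\mathbb E_p|B_{m+r}|\le \mathbb E_p|B_m|+\mathbb E_p[Z_m]\,\mathbb E_p|B_r|. \tag{2.2}$$
Since $\chi(p_c)=\infty$, this forces $\mathbb E_{p_c}Z_m\ge1$ for all $m$.

### 2.2. Arm measures and spinal decomposition

Call a configuration *one-armed* if it contains an infinite open path but not two edge-disjoint ones. It then has a single infinite cluster $K_\infty$. Changing finitely many edges preserves this property.

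An *arm measure* is an invariant measure $\Lambda$, carried by the one-armed configurations, such that $\Lambda(o\leftrightarrow\infty)<\infty$ and
$$\Lambda(\mathcal A\cap\{\omega_F=\xi\})=\mathbb P_{p_c}(\omega_F=\xi)\,\Lambda(\mathcal A) \tag{2.3}$$
for every finite edge set $F$, every $\xi\in\{0,1\}^F$, and every event $\mathcal A$ not depending on $F$. By induction, it suffices to check (2.3) for single edges. An arm measure is $\sigma$-finite. It is *normalized* if $\Lambda(o\leftrightarrow\infty)=1$. In that case we set
$$h(b,F)=\Lambda(b\leftrightarrow\infty\text{ off }F),\qquad \rho(b,S,F)=\Lambda(b\leftrightarrow\infty\text{ and }S\not\leftrightarrow\infty,\text{ both off }F).$$
Both quantities lie in $[0,1]$.

**Lemma 2.2.** *Let $\Lambda$ be a normalized arm measure.*

1. *$\Lambda(u,v\in K_\infty)\le T^2(u,v)$.*
2. *If $F\subset F'\subset F\cup\bar S$, then $0\le h(b,F)-h(b,F')\le\sum_{v\in S}T(b,v)$.*
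3. *Let $C$ be the cluster of $b$ off a fixed edge set $F$. On the event that $C$ is infinite, and given $C$, the edges outside $\bar C\setminus F$ are independent and open with probability $p_c$.*
4. *For finite $S$ and $F$, $\rho(b,S,F)=\mathbb E_{p_c}\,h(b,F\cup\bar C_S)$, where $C_S$ is the set of vertices joined to $S$ off $F$.*

*Proof.* Let $\mathcal A$ be an increasing event depending on finitely many edges. Condition on all other edges and apply (2.3) and the BK inequality. This gives $\Lambda(\mathcal A\circ\{z\leftrightarrow\infty\})\le\mathbb P_{p_c}(\mathcal A)$, and the bound extends to connection events by monotone convergence.

For part 1, some vertex $z$ is joined to $u$, to $v$ and to infinity by edge-disjoint paths. For part 2, on the event measured by the difference, an infinite path from $b$ passes through $S$.

For part 3, let $F'$ be a finite edge set. The event that $F'$ is disjoint from $\bar C\setminus F$, and the value of $C$ on this event, do not depend on $F'$. Hence (2.3) identifies all finite-dimensional conditional laws.

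For part 4, sum (2.3) over the finite values of $C_S$ and use $\theta(p_c)=0$. ∎

We now describe the spine. Suppose that $b\leftrightarrow\infty$ off $\bar S$ in a one-armed configuration. By Menger's theorem, any finite part of the cluster of $b$ off $\bar S$ can be cut from infinity by one edge. So this connection has infinitely many pivotal edges $e_1,e_2,\dots$, which we list in order and orient away from $b$. Let $C_j$ be the cluster of $b$ off $\bar S\cup\{e_j\}$. The finite graphs $C_j$ increase to the whole cluster.

Let $\mathcal C_j(S,b)$ be the set of triples $(C,a',b')$ such that:

- $C$ is a finite connected subgraph that avoids $S$ and contains $b$ and $a'$;
- exactly $j-1$ bridges of $C$ separate $b$ from $a'$;
- $b'$ is a neighbour of $a'$ outside $S\cup C$.

Put $q_S(C)=\frac{p_c}{1-p_c}\mathbb P_{p_c}(C\text{ is a cluster off }\bar S)$. For such a triple, (2.3) gives
$$\Lambda\big(C_j=C,\ e_j=(a',b')\big)=q_S(C)\,h\big(b',\overline{S\cup C}\big). \tag{2.4}$$

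The next proposition is proved in Section 5.

**Proposition 2.3.** *There is exactly one normalized arm measure $\Lambda$. Let $\nu$ be its restriction to $\{o\leftrightarrow\infty\}$. For every continuous, compactly supported $\varphi\ge0$, each subsequential weak limit of the measures*
$$\frac1n\sum_{x\in K}\varphi\big(d_\omega(o,x)/n\big)\,\mathbb P_{p_c}(d\omega)$$
*is a multiple of $\nu$.*

### 2.3. Change of measure and averaging

Give the vertices independent uniform labels, and explore $K$ in stages. In stage $m\ge0$, take the vertices $y\in\partial B_m$ in order of label. For each $y$, reveal its unrevealed edges $\{y,b\}$ one at a time, in order of the label of $b$.

At any moment, let $F$ be the set of revealed edges. Let $S$ be the set of *discovered* vertices, meaning those joined to $o$ by revealed open edges. Define
$$W=\Lambda(S\leftrightarrow\infty\text{ off }F).$$
By (2.3), $W$ is the density of $\nu$ with respect to $\mathbb P_{p_c}$ on the revealed information. Its value at the start of stage $m$ is thus the variable $W_m$ of Theorem 1.3, and $W_0=1$. We keep this definition of $W$ for every value of $p$.

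Applying (2.3) to the next edge $e=\{y,b\}$ shows that revealing it changes $W$ by
$$(\omega_e-p_c)\,\delta_e,\qquad\text{where }\delta_e=\rho(b,S,F\cup\{e\})\in[0,1]. \tag{2.5}$$
Summing over the edges of stage $m$, put $D_m=\sum_e\delta_e$ and $Q_m=p_c(1-p_c)\sum_e\delta_e^2$.

For $y\in\partial B_m$, let $S_y$ consist of the vertices of $\partial B_m$ with smaller labels than $y$. With $F$ taken at the start of stage $m$,
$$W_m=\sum_{y\in\partial B_m}r_y,\qquad r_y=\rho(y,S_y,F). \tag{2.6}$$
In particular, $0\le W_m\le Z_m$ and $0\le Q_m\le D_m\le\Delta Z_m$. By (2.5) and (2.1),
$$\mathbb E_nW_m=1+\frac\gamma n\,\mathbb E_n\sum_{k<m}D_k\le c\qquad(m\le Mn). \tag{2.7}$$

The following averaging result defines our three constants. It is also proved in Section 5.

**Proposition 2.4.** *There are $A,\kappa,\sigma^2\in(0,\infty)$ with the following property. Let $\gamma\in\mathbb R$, and let $\varphi$ be piecewise continuous with compact support. If $Y_m$ is any of*
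$$Z_m-AW_m,\qquad D_m-\kappa W_m,\qquad Q_m-\sigma^2W_m,$$
*then $\mathbb E_n\big|\sum_m\varphi(m/n)Y_m\big|=o(n)$.*

Together with (2.7), this shows that $f_n(s)=\mathbb E_nW_{\lfloor sn\rfloor}$ satisfies $f_n(s)=1+\kappa\gamma\int_0^sf_n+o(1)$, with errors bounded on compact intervals. Gronwall's lemma gives $f_n(s)\to e^{\kappa\gamma s}$. Consequently,
$$\frac1n\,\mathbb E_n|B_{\lfloor tn\rfloor}|\longrightarrow A\int_0^te^{\kappa\gamma s}\,ds. \tag{2.8}$$

## 3. Kolmogorov estimate and Yaglom theorem

### 3.1. The Laplace functional

**Proposition 3.1.** *Fix $\gamma\in\mathbb R$, $t>0$, $\lambda\ge0$ and a piecewise continuous $\varphi\ge0$ on $[0,t]$. Put $N=\lfloor tn\rfloor$, and let $u$ solve*
$$-u'=\varphi+\kappa\gamma u-\tfrac12\sigma^2u^2,\qquad u(t)=\lambda. \tag{3.1}$$
*Then*
$$\lim_{n\to\infty}n\,\mathbb E_n\Big[1-\exp\Big(-\frac\lambda nW_N-\frac1{An^2}\sum_{m<N}\varphi(m/n)Z_m\Big)\Big]=u(0).$$

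*Proof.* The solution $u$ is nonnegative and bounded. By Proposition 2.4 we may replace $Z_m/A$ by $W_m$, so set
$$X=\frac\lambda nW_N+\frac1{n^2}\sum_{m<N}\varphi(m/n)W_m.$$

Write $u_m=u(m/n)$. For an edge $e$ of stage $m$, let $\ell_e$ be the logarithm of the conditional expectation of $\exp(-u_m(\omega_e-p_c)\delta_e/n)$ given the past. Taylor's formula gives, uniformly,
$$\ell_e=n^{-2}\big(-\gamma u_m\delta_e+\tfrac12p_c(1-p_c)u_m^2\delta_e^2\big)+O(n^{-3}).$$
By (2.5), the variable
$$\mathcal M=\exp\Big(-\frac1n\sum_{m<N}u_m(W_{m+1}-W_m)-\sum_e\ell_e\Big)$$
has mean one, where the last sum runs over the edges of stages $m<N$.

Summation by parts and (3.1) give $\mathcal M=\exp(u(0)/n-X+\mathcal R)$, with
$$\mathcal R=\frac1{n^2}\sum_{m<N}\Big[\gamma u_m(D_m-\kappa W_m)-\tfrac12u_m^2(Q_m-\sigma^2W_m)\Big]+\mathcal R'.$$
The term $\mathcal R'$ collects the Taylor remainders and the errors from discretizing $u$. By (2.1) and (2.7), $\mathbb E_n|\mathcal R'|=o(1/n)$. Proposition 2.4 therefore yields $\mathbb E_n|\mathcal R|=o(1/n)$. We also have the deterministic bound $|\mathcal R|\le c|B_N|/n^2$.

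For $L\ge1$, let $\mathcal B=\{|B_N|>Ln^2\}$. By (2.1), $\mathbb P_n(\mathcal B)\le c/(Ln)$. Under the tilted law $\mathcal M\cdot\mathbb P_n$, each edge is open with conditional probability at most $p_n$ when it is revealed. This law is thus stochastically dominated by $\mathbb P_n$. Since $\mathcal B$ is increasing, $\mathbb E_n[\mathcal M;\mathcal B]\le c/(Ln)$.

Outside $\mathcal B$ we have $|e^{\mathcal R}-1|\le e^{cL}|\mathcal R|$. Hence
$$\big|1-e^{u(0)/n}\,\mathbb E_ne^{-X}\big|\le c\,e^{cL}\,\mathbb E_n|\mathcal R|+\frac c{Ln}.$$
Multiply by $n$, let $n\to\infty$, and then let $L\to\infty$. ∎

When $\varphi=0$, we have $u(0)=U(t,\lambda)$, where
$$\frac1{U(t,\lambda)}=\frac{e^{-\kappa\gamma t}}\lambda+\frac{\sigma^2}2\int_0^te^{-\kappa\gamma s}\,ds. \tag{3.2}$$
The limit claimed in Theorem 1.2 is $U(t,\infty)$.

### 3.2. Kolmogorov estimate: proof of Theorem 1.2

Since $W_N\le Z_N$, we have $\mathbb P_n(Z_N>0)\ge\mathbb E_n[1-e^{-\lambda W_N/n}]$. Proposition 3.1 gives the lower bound as $\lambda\to\infty$.

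For the upper bound we use a thin-generation argument, as in [16, 10]. Fix $0<\eta<t/4$. Let $J$ be the set of integers in $[(t-2\eta)n,(t-\eta)n]$, and put $Y=(An^2)^{-1}\sum_{m\in J}Z_m$.

If $Z_N>0$ and $Y\le\varepsilon$, then some $m\in J$ satisfies $1\le Z_m\le2A\varepsilon n/\eta$. By (2.1), such an $m$ exists with probability at most $c/n$. Condition on the exploration up to the first such $m$. For $Z_N$ to be positive, some vertex of $\partial B_m$ must start a geodesic of length $N-m$ in the graph of unrevealed edges. By (2.1), this has conditional probability at most $cZ_m/(\eta n)$. Thus
$$n\,\mathbb P_n(Z_N>0,\ Y\le\varepsilon)\le c\varepsilon/\eta^2.$$

Next apply Proposition 3.1 with $\lambda=0$ and $\varphi=\mu\mathbf 1_{[t-2\eta,\,t-\eta]}$. Since $\varphi$ vanishes on $[0,t-2\eta)$, we have $u(0)\le U(t-2\eta,\infty)$. Markov's inequality gives
$$\limsup_{n\to\infty} n\,\mathbb P_n(Y>\varepsilon)\le\frac{U(t-2\eta,\infty)}{1-e^{-\mu\varepsilon}}.$$
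Let $\mu\to\infty$, then $\varepsilon\to0$, and finally $\eta\to0$. ∎

### 3.3. Yaglom theorem: proof of Theorem 1.3

Take $\gamma=0$. The first assertion of part 1 is (2.8). By Propositions 2.3 and 2.4, the measures in Proposition 2.3 converge to $(A\int\varphi)\,\nu$. Approximating $\mathbf 1_{[0,1]}$ from above and below proves the second assertion.

For part 2, note that $W_n=0$ when $Z_n=0$. Proposition 3.1 and Theorem 1.2 give
$$\mathbb E_{p_c}\big[1-e^{-\lambda W_n/n}\,\big|\,Z_n>0\big]\longrightarrow\frac{U(1,\lambda)}{U(1,\infty)}=1-\frac1{1+\sigma^2\lambda/2}.$$
This identifies the exponential law of mean $\sigma^2/2$.

For part 3, let $n\le m\le(1+\eta)n$. By (2.5) and Proposition 2.4, uniformly in $m$,
$$\mathbb E_{p_c}(W_m-W_n)^2=\mathbb E_{p_c}\sum_{n\le k<m}Q_k\le\sigma^2\eta n+o(n).$$
The difference $W_m-W_n$ vanishes unless $Z_n>0$. The Cauchy–Schwarz inequality therefore gives $\mathbb E_{p_c}|W_m-W_n|\le c\sqrt\eta+o(1)$. Using Proposition 2.4 again,
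$$\limsup_{n\to\infty}\mathbb E_{p_c}|\bar Z_{n,\eta}-AW_n|\le c\sqrt\eta.$$
Divide by $n\mathbb P_{p_c}(Z_n>0)\to2/\sigma^2$ and apply part 2. ∎

## 4. Survival probability and cluster size: proof of Theorem 1.1

Since $\theta$ and $\chi$ are monotone, it suffices to treat the sequences $p_c\pm1/n$.

### 4.1. Proof of Theorem 1.1(1)

Take $\gamma=1$. Theorem 1.2 gives $\limsup n\theta(p_n)\le U(t,\infty)$ for every $t$, and $U(t,\infty)\to2\kappa/\sigma^2$ as $t\to\infty$.

For the lower bound we use $e^{-x}\le1-x+x^2$ for $|x|\le1$. When an edge $e$ is revealed, (2.5) gives
$$\mathbb E_n\big[e^{-(\omega_e-p_c)\delta_e/n}\,\big|\,\text{past}\big]\le1-\frac{\delta_e}{n^2}+\frac{\delta_e^2}{n^2}\le1.$$
Hence $e^{-W_m/n}$ is a supermartingale for all times $m$, including those beyond the range of the averaging estimates.

If $K$ is finite, then $W_m=0$ eventually. Fatou's lemma gives $1-\theta(p_n)\le\mathbb E_ne^{-W_{\lfloor tn\rfloor}/n}$. By Proposition 3.1, $\liminf n\theta(p_n)\ge U(t,1)$. By (3.2), this also tends to $2\kappa/\sigma^2$ as $t\to\infty$. ∎

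### 4.2. Proof of Theorem 1.1(2)

Take $\gamma=-1$. Letting $t\to\infty$ in (2.8) gives $\liminf\chi(p_n)/n\ge A/\kappa$.

Again by (2.8), there is $m\in[tn,(t+1)n]$ with $\mathbb E_nZ_m\le Ae^{-\kappa t}+o(1)$. Use this $m$ in (2.2) and let $r\to\infty$. As $\chi(p_n)<\infty$, for large $t$ we obtain
$$\limsup_{n\to\infty}\frac{\chi(p_n)}n\le\frac{A/\kappa}{1-Ae^{-\kappa t}}.$$
Now let $t\to\infty$. ∎

### 4.3. Proof of Theorem 1.1(3)

Apply Proposition 3.1 with $\gamma=\lambda=0$ and $\varphi\equiv A$. As $t\to\infty$, the value $u(0)$ tends to $\sqrt{2A/\sigma^2}$. Moreover, $n\mathbb P_{p_c}(Z_{\lfloor tn\rfloor}>0)\le c/t$ for $t\ge1$. Therefore
$$n\,\mathbb E_{p_c}\big[1-e^{-|K|/n^2}\big]\longrightarrow\sqrt{2A/\sigma^2}.$$
By monotonicity, $\mathbb E_{p_c}[1-e^{-s|K|}]\sim\sqrt{2As/\sigma^2}$ as $s\downarrow0$. Karamata's Tauberian theorem and the monotone density theorem give the result. ∎

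## 5. Proofs of the technical results

### 5.1. Uniqueness of the arm measure

**Lemma 5.1.** *There is at most one normalized arm measure.*

*Proof.* Suppose that $\Lambda_1\ne\Lambda_2$ are two such measures. Their densities with respect to $\Lambda_1+\Lambda_2$ are almost everywhere unchanged by any given automorphism, and by flipping any given edge. Hence the positive and negative parts of $\Lambda_1-\Lambda_2$ are arm measures. Neither part vanishes, because $\Lambda_1$ and $\Lambda_2$ give equal mass to each event $\{v\leftrightarrow\infty\}$.

After normalizing, we obtain mutually singular arm measures $\Lambda$ and $\Lambda'$. Let $h$ and $h'$ be the corresponding functions from Section 2.2. Set
$$f(S,b)=\min\{h(b,\bar S),h'(b,\bar S)\},\qquad I=\sum_{b\sim o}\int_{\{o\in K_\infty\}}f(K_\infty,b)\,d\Lambda.$$
Note that $f(S,b)=0$ when $b\in S$. We show that $I$ is both positive and zero.

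**Step 1: $I>0$.** By Theorem 2.1, choose $z$ with $T^3(o,z)<1$. Lemma 2.2(1) gives
$$\int_{\{o\in K_\infty\}}\sum_{v\in K_\infty}T(z,v)\,d\Lambda\le T^3(o,z)<1.$$
So the integrand is less than one on a set of positive measure. On that set, Lemma 2.2(2) gives $f(K_\infty,z)>0$.

Follow a shortest path in $G$ from $z$ to $K_\infty$, and let $b$ be its last vertex outside $K_\infty$. By (2.3), opening this path costs only a positive factor, so $f(K_\infty,b)>0$. Since there are countably many edges, invariance gives $I>0$.

**Step 2: moving the cut along the spine.** For $j\ge1$, define the invariant function
$$\Phi_j(x,y)=\sum_{b\sim x}\int_{\{x\in K_\infty\}}\ \sum_{\substack{(C,a',b')\in\mathcal C_j(K_\infty,b)\\ a'=y}}q_{K_\infty}(C)\,f(K_\infty\cup C,b')\,d\Lambda.$$
We claim that $\sum_x\Phi_j(x,o)=I$.

In the integral defining $I$, rename the neighbour of $o$ as $b'$. Decompose according to the $j$-th pivotal edge $(b,x)$ for $o\leftrightarrow\infty$, oriented away from $o$, and the finite graph $C$ that it cuts off. Exactly $j-1$ bridges of $C$ separate $o$ from $b$.

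Closing $(b,x)$ is a bijection onto the event that $x\in K_\infty$ and the cluster of $b$ is $C$. The original measure is $p_c/(1-p_c)$ times that of the image, and the original infinite cluster has vertex set $K_\infty\cup C$. By Lemma 2.2(3), given the new $K_\infty$, the cluster of $b$ is distributed as a critical cluster off $\overline{K_\infty}$. These two factors combine to $q_{K_\infty}(C)$, which proves the claim.

The mass-transport principle now yields
$$I=\sum_{b\sim o}\int_{\{o\in K_\infty\}}O_j(K_\infty,b)\,d\Lambda,\qquad O_j(S,b)=\sum_{(C,a',b')\in\mathcal C_j(S,b)}q_S(C)f(S\cup C,b'). \tag{5.1}$$

**Step 3: $I=0$.** Fix $S$ and $b\notin S$, and restrict $\Lambda$ and $\Lambda'$ to $\{b\leftrightarrow\infty\text{ off }\bar S\}$. By (2.4), $O_j(S,b)$ is the total mass of the minimum of the two laws of $(C_j,e_j)$. In particular it is at most one.

The $\sigma$-fields generated by $(C_j,e_j)$ increase with $j$, and together they generate the cluster of $b$ off $\bar S$. By Lemma 2.2(3), both measures have the same conditional law given this cluster. Since $\Lambda\perp\Lambda'$, the two laws of the cluster must be mutually singular.

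Martingale convergence therefore gives $O_j(S,b)\to0$. Dominated convergence in (5.1) gives $I=0$, a contradiction. ∎

### 5.2. Size-biased limits: proof of Proposition 2.3

For $U\subset G_R$, let $\mathcal H(U,R)$ be the event that there are no two edge-disjoint open paths from $U$ to $G_R^c$. This is a cylinder event, and it does not depend on the edges with both ends in $U$.

Suppose that $\mathcal H(U,R)$ holds and that some $x\notin G_R$ is connected to $U$. By Menger's theorem, there is a set $N$ with $U\subset N\subset G_R$ that is left by exactly one open edge $(a^*,b^*)$, where $a^*\in N$. It follows that:

- $d_\omega(x,v)=d_\omega(x,b^*)+1+d_\omega(a^*,v)$ for $v\in N$;
- the distances from $x$ to vertices outside $N$ do not depend on the edges inside $U$.

We refer to these two facts as the *bottleneck property*.

A sequence of *weights* consists of invariant functions $w_n(\omega,x,v)\in[0,1]$ that vanish unless $d_\omega(x,v)\le Mn$. The weights are *stable* if, for all $U\subset G_R$,
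$$\sup|w_n(\omega,x,u)-w_n(\omega',x,v)|\to0.$$
The supremum is over $x\notin G_R$, over $u,v\in U$, and over $\omega,\omega'\in\mathcal H(U,R)$ that differ only on edges inside $U$, subject to $x\leftrightarrow u$ in $\omega$ and $x\leftrightarrow v$ in $\omega'$. Define
$$\nu_n^v(d\omega)=\frac1n\sum_xw_n(\omega,x,v)\,\mathbb P_n(d\omega).$$
By (2.1), these measures have bounded mass.

**Lemma 5.2.** *For any weights and any $v\in U\subset G_R$,*
$$\limsup_{n\to\infty}\nu_n^v\big(\mathcal H(U,R)^c\big)\le c\,|U|\,\mathbb P_{p_c}(U\leftrightarrow G_R^c), \tag{5.2}$$
*with $c$ independent of $U$ and $R$. If the weights are stable, every subsequential weak limit of $\nu_n^o$ is the restriction to $\{o\leftrightarrow\infty\}$ of an arm measure, possibly zero.*

*Proof.* The vertices $x\in G_R$ contribute $O(1/n)$ to every quantity below, so we discard them.

On $\mathcal H(U,R)^c$, take two edge-disjoint open paths from $U$ to $G_R^c$. Follow a geodesic from $x$ towards $v$ until it meets $U$ or one of these paths, and then continue along that path to $U$. This produces a connection from $x$ to $U$ of length at most $Mn+|G_R|$, edge-disjoint from a connection from $U$ to $G_R^c$. The BK inequality and (2.1) give (5.2).

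Now let the weights be stable, and pass to a convergent subsequence. By invariance, $\nu_n^v$ converges to some $\nu^v$ for every $v$, and this family is equivariant. The event that the cluster of $v$ lies in $G_R$ has $\nu_n^v$-mass $O(1/n)$. Together with (5.2) and $\theta(p_c)=0$, this shows that $\nu^v$ is carried by one-armed configurations in which $v\leftrightarrow\infty$.

Stability with $\omega'=\omega$ and $U=\{u,v\}$ shows that $\nu^u$ and $\nu^v$ agree on every cylinder event contained in $\{u\leftrightarrow v\}\cap\mathcal H(U,R)$. Letting $R\to\infty$, they agree on $\{u,v\in K_\infty\}$. Hence there is an invariant measure $\Lambda$ whose restriction to each $\{v\leftrightarrow\infty\}$ is $\nu^v$.

It remains to check (2.3) for a single edge $e$. Let $U$ consist of $v$ and the ends of $e$, and set
$$\mathcal D=\mathcal H(U,R)\cap\{v\leftrightarrow G_R^c\text{ off }e\}.$$
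This cylinder event does not depend on $e$. On $\mathcal D$, the bottleneck property shows that flipping $e$ affects neither $\{x\leftrightarrow v\}$ for $x\notin G_R$ nor $\{v\leftrightarrow\infty\}$.

Stability, (2.1) and $p_n\to p_c$ then give
$$(1-p_c)\,\nu^v(\mathcal A\cap\mathcal D,\ \omega_e=1)=p_c\,\nu^v(\mathcal A\cap\mathcal D,\ \omega_e=0)$$
for every cylinder event $\mathcal A$ not depending on $e$. As $v$ and $R$ vary, the flip-invariant sets $\mathcal D\cap\{v\leftrightarrow\infty\}$ cover all one-armed configurations. This proves (2.3). ∎

*Proof of Proposition 2.3.* Let $0\le\varphi\le1$ be continuous with compact support. By the bottleneck property, the weights $\varphi(d_\omega(x,v)/n)$ are stable. If $\gamma=0$ and $\varphi=1$ on $[0,1]$, then $\nu_n^o$ has mass at least one, because $\mathbb E_{p_c}Z_m\ge1$. Lemma 5.2 therefore produces a nonzero arm measure. The remaining assertions follow from Lemmas 5.1 and 5.2. ∎

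### 5.3. Averaging: proof of Proposition 2.4

Call $g(\omega,y)$ *local* if it is bounded, invariant, and depends only on the edges within a fixed distance of $y$.

**Lemma 5.3.** *Let $g$ be local, and put $\bar g=\int g(\omega,o)\,d\nu$. For every $\gamma$ and every continuous, compactly supported $\varphi$,*
$$\mathbb E_n\Big|\sum_{y\in K}\varphi\big(d_\omega(o,y)/n\big)\big(g(\omega,y)-\bar g\big)\Big|=o(n).$$

*Proof.* We may assume that $\bar g=0$, $|g|\le1$ and $0\le\varphi\le1$, with $\varphi$ supported in $[0,M]$. Put
$$\Sigma_x=\sum_{y:\,y\leftrightarrow x}\varphi\big(d_\omega(x,y)/n\big)\,g(\omega,y).$$
By the bottleneck property, the modifications in the definition of stability change $\Sigma_x$ by $O(1)$. So for every Lipschitz $\psi:\mathbb R\to[0,1]$, the weights $\varphi(d_\omega(x,v)/n)\,\psi(\Sigma_x/n^2)$ are stable. Mass transport and Lemmas 5.1 and 5.2 give
$$\frac1n\,\mathbb E_n\big[\Sigma_o\,\psi(\Sigma_o/n^2)\big]=\int g(\omega,o)\,d\nu_n^o\longrightarrow0.$$

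By linearity, the same holds for $\psi(s)=\max\{-1,\min\{s/\varepsilon,1\}\}$. For this choice,
$$|\Sigma_o|\le\Sigma_o\,\psi(\Sigma_o/n^2)+\min\{|B_{\lfloor Mn\rfloor}|,\varepsilon n^2\}.$$
With $r=\lceil\sqrt\varepsilon\,n\rceil$, the last term has expectation at most
$$\mathbb E_n|B_r|+\varepsilon n^2\,\mathbb P_n(Z_r>0)\le c\sqrt\varepsilon\,n$$
for large $n$. Let $\varepsilon\to0$. ∎

*Proof of Proposition 2.4.* Each of $W_m,D_m,Q_m$ has the form $\sum_{y\in\partial B_m}g_y$. Here $g_y$ is $r_y$, or the sum of $\delta_e$ or of $p_c(1-p_c)\delta_e^2$ over the edges revealed from $y$. We approximate $g_y$ by local functions.

Each $r_y$ and each $\delta_e$ has the form $\rho=\rho(b,S,F)$, evaluated at a stopping time of the exploration. The vertex $b$ is $y$ or a neighbour of $y$, the set $S$ consists of discovered vertices, and $F$ is the revealed set, together with $e$ in the second case. Throughout, $y$ ranges over $B_{\lfloor Mn\rfloor}$.

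**Step 1: truncation in space.** We evaluate $\rho$ by Lemma 2.2(4), using an independent critical configuration $\omega^c$. Let $\mathbb E^c$ denote expectation over $\omega^c$ alone.

For $k<L$, let $E_k$ be the set of edges with both ends in $G_k(y)$. Let $C_S^L$ be the set of vertices joined to $S$ by $\omega^c$-open paths off $F$ that stay in $G_L(y)$. Define
$$\rho^{k,L}=\mathbb E^c\,h\big(b,(F\cup\overline{C_S^L})\cap E_k\big).$$

Let $\hat K$ be the cluster of $o$ in the configuration that equals $\omega$ on the revealed edges and $\omega^c$ elsewhere. Every edge of $F\cup\bar C_S$ touches $\hat K$. Also, $C_S$ and $C_S^L$ agree on $G_k(y)$ unless $\omega^c$ joins $G_k(y)$ to $G_L(y)^c$. Lemma 2.2(2) and the bound $T(b,v)\le T(y,v)/p_c$ give
$$|\rho-\rho^{k,L}|\le\mathbb P_{p_c}(G_k\leftrightarrow G_L^c)+p_c^{-1}\,\mathbb E^c\sum_{v\in\hat K\setminus G_{k-1}(y)}T(y,v).$$

**Step 2: the triangle bound.** If $p_n>p_c$, keep each revealed open edge with probability $p_c/p_n$. If $p_n<p_c$, open each revealed closed edge with probability $(p_c-p_n)/(1-p_n)$. Either operation turns the combined configuration into critical percolation.

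The event $\{y\in B_{\lfloor Mn\rfloor},\,v\in\hat K\}$ is witnessed by open paths using at most $2Mn+2$ revealed edges. These all remain open with probability bounded below. So this event has probability at most
$$c\,\mathbb P_{p_c}\big(d_\omega(o,y)\le Mn,\ o\leftrightarrow v\big)\le c\sum_u\mathbb P_{p_c}\big(u\in B_{\lfloor Mn\rfloor}\big)\,T(u,y)\,T(u,v),$$
where the second bound is the BK inequality. Summing over $y$, we obtain
$$\frac1n\,\mathbb E_n\sum_y|\rho-\rho^{k,L}|\le c\,\mathbb P_{p_c}(G_k\leftrightarrow G_L^c)+c\sum_{\substack{y,v:\\ v\notin G_{k-1}(y)}}T(o,y)T(y,v)T(v,o).$$
The last sum is a tail of the convergent triangle diagram. Hence the right side tends to zero as $L\to\infty$ and then $k\to\infty$.

**Step 3: removing the dependence on the root.** Let $U=G_{L+1}(y)$. The quantity $\rho^{k,L}$, and the list of edges revealed from $y$, are determined by three things: the edge states in $U$, the labels in $U$, and the differences $d_\omega(o,v)-d_\omega(o,y)$ for $v\in U$.

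Suppose that $o\notin G_R(y)$ and that there are no two edge-disjoint open paths from $U$ to $G_R(y)^c$. By the bottleneck property, these differences are unchanged when $d_\omega(o,\cdot)$ is replaced by $d_\omega(G_R(y)^c,\cdot)$. Make this replacement when there is exactly one such path up to edge-disjointness, and use the value zero otherwise. The result is a local function of the states and labels.

By mass transport and (5.2), the expected number of vertices $y$ at which this changes the value is at most
$$cn\,|U|\,\mathbb P_{p_c}(G_{L+1}\leftrightarrow G_R^c)+o(n).$$
The coefficient of $n$ tends to zero as $R\to\infty$.

Finally, we average the local function over the labels. Each label affects boundedly many terms. So, given $\omega$, the resulting change in a weighted sum over $y$ has mean zero and variance at most $c|B_{\lfloor Mn\rfloor}|$. Its expected absolute value is $O(\sqrt n)$.

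**Step 4: the constants.** The local approximations above are uniformly bounded and do not depend on $\gamma$ or $M$. Apply Lemma 5.3 to them, and pass to a subsequence along which their $\nu$-means converge. We obtain constants $\bar r,\bar d,\bar q\ge0$, independent of $\gamma$, such that
$$\mathbb E_n\Big|\sum_m\varphi(m/n)(W_m-\bar rZ_m)\Big|=o(n)$$
for continuous $\varphi$. The same holds for $D_m-\bar dZ_m$ and for $Q_m-\bar qZ_m$.

When $\gamma=0$ we have $\mathbb E_{p_c}W_m=1$, so $\bar r>0$. Set $A=1/\bar r$, $\kappa=A\bar d$ and $\sigma^2=A\bar q$. This proves the required estimates for continuous $\varphi$.

By (2.7), the generations in a fixed macroscopic interval of length $\eta n$ then have expected total size at most $c\eta n+o(n)$. The estimates therefore extend to piecewise continuous $\varphi$.

It remains to prove positivity. At $p_c$, the Cauchy–Schwarz inequality and Theorem 2.1 give
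$$1=(\mathbb E_{p_c}W_n)^2\le\mathbb P_{p_c}(Z_n>0)\,\mathbb E_{p_c}W_n^2\le\frac cn\big(1+\sigma^2n+o(n)\big).$$
Hence $\sigma^2>0$. Since $Q_m\le D_m$, we also have $\kappa\ge\sigma^2>0$. ∎
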